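\documentclass[12pt, reqno]{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Ad}{\mathbf A}
\renewcommand{\O}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fy}{\mathfrak y}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fb}{\mathfrak b}
\newcommand{\defining}[1]{\textbf{#1}}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

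\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newtheoremstyle{citing}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{varthm}{}

\numberwithin{equation}{section}

\title{Rational points on Fano manifolds of large index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and without an exceptional
set, for every Fano manifold over a number field whose dimension is large
compared with its coindex. The Hasse principle and weak approximation follow.
In each coindex, this leaves out only finitely many deformation families. No
embedding, equations or group action are assumed. We obtain equations from the
rational curves on the manifold, and then count their solutions by the circle
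method.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A \defining{Fano manifold} is a smooth, projective, geometrically integral
variety $X$ with $-K_X$ ample. Its \defining{index} is the largest integer $r$
such that $-K_X=rL$ for some divisor class $L$ over the algebraic closure, and
$L$ is the \defining{fundamental class}. If $n=\dim X$, the \defining{coindex}
of $X$ is
\[ c=n+1-r. \]

Coindex $0$ gives projective spaces and coindex $1$ gives quadrics~\cite{KO}.
Coindex $2$ gives the remaining Del Pezzo surfaces and their analogues in
higher dimension, classified by Fujita~\cite{Fujita}. Coindex $3$ was treated
by Mukai~\cite{Mukai}. No complete classification is known in any larger
coindex.

In this paper we count the rational points of bounded height on Fano manifolds
of arbitrary coindex and large dimension.

The closest earlier result concerns varieties that come with an embedding of
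small degree. It is due to Browning and Heath-Brown over $\Q$, and to Frei and
Madritsch in general.

\begin{thm}[\cite{BHB}, \cite{FM}]\label{thm:BHB}
Let $X\subset\PP^m$ be a smooth, geometrically integral variety of degree $d$
over a number field. If $\dim X\geq (d-1)2^d-1$, then $X$ satisfies the Hasse
principle, weak approximation and the Manin--Peyre conjecture.
\end{thm}

Our main theorem replaces the embedding by a condition on the canonical class
alone.

\begin{thm}\label{thm:main}
For every $c\geq0$ there is an integer $n_0(c)$ with the following property.
Let $X$ be a Fano manifold of coindex $c$ and dimension $n\geq n_0(c)$ over a
number field $K$. Then $X$ satisfies the Hasse principle and weak
approximation, and for every anticanonical height $H$,
\[ \#\{x\in X(K): H(x)\leq B\}=\bigl(\alpha(X)\tau(X)+o(1)\bigr)B . \]
Moreover, the rational points are equidistributed for the Tamagawa measure.
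\end{thm}

Here $\alpha(X)=1/r$ is the nef cone volume and $\tau(X)$ is the Tamagawa
number; both are defined in Section~\ref{section:constant}. Fano manifolds of a
given dimension form a bounded family~\cite{KMM}. Hence, in each coindex,
Theorem~\ref{thm:main} covers every member of all but finitely many deformation
families. The bound $n_0(c)$ does not depend on $K$. We have not computed it
for general $c$.

The fundamental class need not be very ample, or even free, however large $n$
is. We therefore work with the section ring $R=\bigoplus_{k\geq0}H^0(X,kL)$. We
call $X$ a \defining{weighted complete intersection} if $R$ has a minimal
homogeneous presentation
\begin{equation}\label{eq:presentation}
R=\C[x_1,\dots,x_N,z_1,\dots,z_b]/(F_1,\dots,F_e)
\end{equation}
in which the $F_j$ form a regular sequence. Here $\deg x_i=1$,
$\deg z_i=w_i\geq2$ and $\deg F_j=d_j\geq2$. The \defining{type} of $X$ is the
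list $(w_1,\dots,w_b;d_1,\dots,d_e)$, which omits $N$. By adjunction,
\begin{equation}\label{eq:index}
r=N+\sum_i w_i-\sum_j d_j,\qquad c=\sum_j(d_j-1)-\sum_i(w_i-1).
\end{equation}

Theorem~\ref{thm:main} is the combination of two statements. The arithmetic one
is proved in Sections~\ref{section:cone} and~\ref{section:final}.

\begin{thm}\label{thm:wci}
Let $X$ be a Fano manifold over a number field such that $X_\C$ is a weighted
complete intersection. If $\dim X$ is large in terms of the type, then the
conclusions of Theorem~\ref{thm:main} hold for $X$.
\end{thm}

The geometric one occupies Sections~\ref{section:lines}--\ref{section:ring}.

\begin{thm}\label{thm:structure}
A complex Fano manifold whose dimension is large in terms of its coindex $c$ is
a weighted complete intersection. Its type belongs to a finite set that depends
only on $c$.
\end{thm}

For Theorem~\ref{thm:structure}, we observe that a section of $kL$ is a
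polynomial of degree at most $k$ along each line in $X$. These differential
equations bound the numerator of the Hilbert series of $R$ independently of
$n$. The use of rational curves to bound sections goes back to
Nadel~\cite{Nadel} and Koll\'ar, Miyaoka and Mori~\cite{KMM}; see also
Hwang~\cite{Hwang2}. The distribution spanned by the lines comes from work of
Hwang and Mok~\cite{HM}. We then control the base locus of $|L|$ through log
canonical centres, following Kawamata~\cite{Kawamata} and Ambro~\cite{Ambro}.
The last step uses the theorem of Ananyan and Hochster~\cite{AH}, whose
relevance to complete intersections was brought out by Erman, Sam and
Snowden~\cite{ESS}.

For Theorem~\ref{thm:wci}, we expand each variable $z_i$ in digits with respect
to a base that is itself a variable. This turns a weighted counting problem
into an unweighted one, to which~\cite{FM} applies.

\subsection*{Manin's conjecture}

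The conjecture of~\cite{FMT} predicts that a Fano manifold of Picard rank
$\rho$ with dense rational points has asymptotically $c(X)B(\log B)^{\rho-1}$
points of anticanonical height at most $B$, once an exceptional set is removed.
Peyre~\cite{Peyre} gave a formula for $c(X)$, one factor of which is the volume
$\alpha(X)$. For generalized Del Pezzo surfaces this volume was determined by
Derenthal, Joyce and Teitler~\cite{DJT} and by Derenthal, Elsenhans and
Jahnel~\cite{DEJ}.

Proofs of the asymptotic formula have relied on a group action, or on explicit
equations for the variety or its torsors. For ordinary Del Pezzo surfaces
see~\cite{Breteche,BB,BD,HBL}. For complete intersections in many variables
see~\cite{Birch,Skinner,BHB,FM,Loughran} and the recent work~\cite{KY} on
quadrics. The present paper shows that a large index is enough by itself. Our
method gives nothing in small dimension. In particular, it does not reach the
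Del Pezzo surfaces of low degree that motivated~\cite{DJT}, and the case of
smooth cubic surfaces remains open.

\section{Definition of Peyre's constant}\label{section:constant}

Let $K$ be a number field with ring of adeles $\Ad=K_\infty\times\Ad_f$. Let
$\Delta$ be the absolute value of its discriminant, and $\kappa$ the residue of
$\zeta_K$ at $1$. For a finite place $v$, let $q_v$ be the order of the residue
field. We give $K_v$ the Lebesgue measure if $v$ is real, twice the Lebesgue
measure if $v$ is complex, and the measure in which $\O_v$ has volume $1$ if
$v$ is finite. The absolute value $|\cdot|_v$ is the factor by which
multiplication scales this measure. The Tamagawa measure on $\Ad^\times$ is
\[
d^\times\lambda=\kappa^{-1}\Delta^{-1/2}
\prod_{v\mid\infty}\frac{d\lambda_v}{|\lambda_v|_v}
\prod_{v\nmid\infty}(1-q_v^{-1})^{-1}\frac{d\lambda_v}{|\lambda_v|_v}.
\]
By the class number formula,
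\begin{equation}\label{eq:tamagawa}
\int_{\Ad^\times/K^\times}g(|\lambda|)\,d^\times\lambda
=\int_0^\infty g(t)\,\frac{dt}{t}.
\end{equation}

Let $X$ be a Fano manifold over $K$ with $n>2c$. Then $r>n/2+1$, so
$\Pic X_\C=\Z L$ by Wi\'sniewski's theorem~\cite{Wisniewski}. The cone of
curves is a ray, and its volume in the sense of~\cite{Peyre,DJT} is
\[ \alpha(X)=1/r. \]
The cohomological factor in the conjectured constant is $1$.

Fix an adelic metric $(\|\cdot\|_v)_v$ on the anticanonical bundle. It defines
the \defining{height} $H(x)=\prod_v\|s(x)\|_v^{-1}$, where $s$ is a local
section that does not vanish at $x$. It also defines measures
$\tau_v=\|\partial_1\wedge\dots\wedge\partial_n\|_v\,dx_1\cdots dx_n$ on
$X(K_v)$. The \defining{Tamagawa measure} on $X(\Ad)$ is
\[
\tau=\kappa\,\Delta^{-n/2}\prod_{v\mid\infty}\tau_v
\prod_{v\nmid\infty}(1-q_v^{-1})\tau_v .
\]
It has full support, and its total mass is $\tau(X)$;
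see~\cite[Section~2]{Peyre}.

\begin{defn}\label{defn:MP}
We say that $X$ has the \defining{Manin--Peyre property} if, for every adelic
metric and every continuous function $f$ on $X(\Ad)$,
\[
\lim_{B\to\infty}\frac1B\sum_{\substack{x\in X(K)\\H(x)\leq B}}f(x)
=\alpha(X)\int_{X(\Ad)}f\,d\tau .
\]
\end{defn}

This property implies that $X(K)$ is dense in $X(\Ad)$, so it contains all the
conclusions of Theorem~\ref{thm:main}. It holds trivially when $X(\Ad)$ is
empty.

\section{Lines on Fano manifolds}\label{section:lines}

Theorem~\ref{thm:structure} is clear for $c=0$.

\begin{convention}
In Sections~\ref{section:lines}--\ref{section:ring}, $X$ is a complex Fano
manifold of coindex $c\geq1$ whose dimension $n$ is large in terms of $c$. A
quantity is \defining{bounded} if its absolute value has an upper bound that
depends only on $c$. The letter $C$ denotes a bounded positive constant, which
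may change from one occurrence to the next.
\end{convention}

By Mori's theorem, $X$ is covered by rational curves of anticanonical degree at
most $n+1$. Since $n+1<2r$, these curves have $L$-degree $1$. A general member
$f\colon\PP^1\to X$ of a covering family of them satisfies
\begin{equation}\label{eq:standard}
f^*T_X\cong\O(2)\oplus\O(1)^{r-2}\oplus\O^{c};
\end{equation}
see~\cite[IV.2.9, V.1.6]{Kollar} or~\cite[Section~1]{Hwang1}. Fix such a
family, and let $M$ be the open subset of the corresponding component of
$\Hom(\PP^1,X)$ on which \eqref{eq:standard} holds. We call the elements of $M$
\defining{lines}. They are immersions, and $M$ is stable under
reparametrization. Write $(f^*T_X)^+$ for the subbundle
$\O(2)\oplus\O(1)^{r-2}$.

The evaluation map $M\to X$, $f\mapsto f(0)$, is smooth. Let $M_x$ be its fibre
over $x$, and put
\[ \cC_x=\{f'(0):f\in M_x\}\subset T_xX,\qquad P_f=(f^*T_X)^+_0 . \]
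The tangent space of $M_x$ at $f$ consists of the sections of $f^*T_X$ that
vanish at $0$. Their derivatives at $0$ fill out $P_f$. Hence every vector of
$P_f$ is the velocity of a holomorphic arc in $\cC_x$ through $f'(0)$. Note
that $P_f$ has codimension $c$ in $T_xX$.

Let $W_x$ be the linear span of $\cC_x$, so that $P_f\subset W_x$. Over a dense
open subset $X^0$ of the image of $M$, the spaces $W_x$ form a subbundle $W$ of
the tangent bundle. The next two lemmas are due to Hwang and
Mok~\cite{HM,Hwang1}; we include their short proofs.

\begin{lem}\label{lem:generating}
At a general point of $X$, the sections of $W$ and their iterated Lie brackets
span the tangent space.
\end{lem}

\begin{proof}
Otherwise they generate a foliation of some codimension $q$ with $0<q<n$. Its
conormal sheaf $\mathcal N\subset\Omega_X^1$ is a subbundle away from a set of
codimension at least $2$. A general line $f$ avoids this
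set~\cite[II.3.7]{Kollar} and is tangent to the foliation. The Bott connection
then shows that $f^*\mathcal N$ has degree $0$. As $\Pic X=\Z L$, the
determinant of $\mathcal N$ is trivial. This gives a non-zero section of
$\Omega_X^q$, whereas $h^0(\Omega_X^q)=h^q(\O_X)=0$.
\end{proof}

\begin{lem}\label{lem:isotropic}
Let $x\in X^0$ and $f\in M_x$. The bracket $\bigwedge^2W_x\to T_xX/W_x$
vanishes on $\bigwedge^2P_f$.
\end{lem}

\begin{proof}
Let $M'$ be the manifold of lines $g$ with $g(\infty)=f(\infty)$, and let
$\epsilon\colon M'\times\Aff^1\to X$ be the evaluation map. The image of
$d\epsilon$ at $(g,t)$ is $(g^*T_X)^+_t$, which lies in $W$ whenever
$g(t)\in X^0$. So if a $1$-form $\theta$ defined near $x$ annihilates $W$, then
$\epsilon^*\theta=0$. It follows that $\epsilon^*d\theta=0$, and thus $d\theta$
vanishes on $P_f$.
\end{proof}

We deduce that all non-zero brackets are accounted for by boundedly many
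directions.

\begin{lem}\label{lem:splitting}
Let $x\in X^0$. There are boundedly many lines $f_1,\dots,f_m\in M_x$ and a
decomposition $W_x=\fy\oplus W'$ with the following properties.
\begin{enumerate}
\item The space $W'$ is spanned by the vectors $\alpha_i=f_i'(0)$.
\item We have $P_{f_i}+W'=W_x$ for each $i$.
\item The bracket of $\fy$ with $W_x$ is zero in $T_xX/W_x$.
\end{enumerate}
\end{lem}

\begin{proof}
The bracket consists of at most $c$ alternating forms on $W_x$. By
Lemma~\ref{lem:isotropic}, each has rank at most $2c$. So their common kernel
$\fz$ has codimension at most $2c^2$ in $W_x$.

The vectors $f'(0)$ from any one component of $M_x$ span a subspace of
codimension at most $c$. We may therefore select at most $c+1$ components whose
vectors together span $W_x$. If $U\subset W_x$ is any fixed subspace of
codimension at most $2c^2$, then $2c^2$ general lines from each selected
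component give vectors that span $W_x/U$.

Now take $2c^2+1$ general lines from each selected component. Apply the last
statement with $U=P_{f_i}$ and the lines other than $f_i$ to get (2). With
$U=\fz$ we get $W'+\fz=W_x$, so $W'$ has a complement $\fy$ contained in $\fz$.
\end{proof}

\section{The Hilbert series}\label{section:hilbert}

In this section we show that the Hilbert series of $R$ differs from that of a
polynomial ring by one of finitely many factors.

\subsection{The module of a linear system}

Put $W^0=0$, $W^1=W$ and $W^{i+1}=W^i+[W,W^i]$. Near a general point $x$ these
are subbundles, and $W^{c+1}=T_X$ by Lemma~\ref{lem:generating}. The bracket
makes
\[ \fn=\bigoplus_{i\geq1}W^i_x/W^{i-1}_x \]
into a graded nilpotent Lie algebra generated by $W_x$. This is the usual
\defining{symbol algebra} of the distribution.

Fix $k\geq0$ and suppose that $V=H^0(X,kL)$ is non-zero. After trivializing $L$
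near $x$, evaluation of sections gives a function $\sigma$ with values in
$V^*$. Define subsheaves of $V^*\otimes\O$ by
\[ J_{-1}=0,\qquad J_0=\O\sigma,\qquad J_{j+1}=J_j+W\cdot J_j, \]
where vector fields act by differentiation. Their union is stable under all
derivations, by Lemma~\ref{lem:generating}. It is therefore all of
$V^*\otimes\O$, since the Taylor coefficients of $\sigma$ span $V^*$. We take
$x$ so general that all the $J_j$ are subbundles near $x$. Let $E_j$ be the
fibre of $J_j/J_{j-1}$ at $x$, and put $E=\bigoplus_jE_j$. Then
$\dim E=\dim V$.

A section $\xi$ of $W^i$ maps $J_j$ into $J_{j+i}$. The induced map
$J_j/J_{j-1}\to J_{j+i}/J_{j+i-1}$ is $\O$-linear, and it depends
$\O$-linearly on the class of $\xi$ in $W^i/W^{i-1}$. Thus $E$ is a graded
$\fn$-module. It is generated by $v=\sigma(x)\in E_0$.

\begin{lem}\label{lem:relation}
We have $\alpha^{k+1}v=0$ for every $\alpha\in\cC_x$.
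\end{lem}

\begin{proof}
Write $\alpha=f'(0)$. Choose a holomorphic section $\xi$ of $W$ near $x$ with
$\xi(f(t))=f'(t)$ for small $t$. Then
$(\xi^j\sigma)(x)=(\sigma\circ f)^{(j)}(0)$ for all $j$. Since
$f^*(kL)=\O(k)$, the function $\sigma\circ f$ is a unit times a vector-valued
polynomial of degree at most $k$. Its derivative of order $k+1$ at $0$ is
therefore a linear combination of the lower ones, and so lies in the fibre
of~$J_k$.
\end{proof}

\subsection{A bound for the number of sections}

We first treat Lie algebras of fixed dimension.

\begin{lem}\label{lem:nilpotent}
Let $\fn'$ be a nilpotent Lie algebra of dimension $g$, generated by
$\alpha_1,\dots,\alpha_m$. Let $E'$ be a finite-dimensional module on which
$\fn'$ acts nilpotently. Suppose that $E'$ is generated by a vector $u$ with
$\alpha_i^{l+1}u=0$ for all $i$. Then
\[ \dim E'\leq\bigl((g+2)^gl+1\bigr)^g . \]
\end{lem}

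\begin{proof}
The unipotent group of $\fn'$ acts on $E'$ and is generated by the subgroups
$\exp(\C\alpha_i)$. As long as a product of such subgroups is not dense,
multiplying it by a suitable further one increases its dimension. So a product
of $g$ of them is dense. It follows that $E'$ is spanned by the vectors
$\beta_1^{j_1}\cdots\beta_g^{j_g}u$, where $\beta_1,\dots,\beta_g$ is a fixed
sequence taken from the $\alpha_i$.

Let $w$ be a product of $j$ generators in the enveloping algebra $U(\fn')$, and
let $\beta$ be a generator. Then $(\ad\beta)^hw=0$ for $h>gj$. Hence
\[ \beta^awu=\sum_h\binom ah\bigl((\ad\beta)^hw\bigr)\beta^{a-h}u \]
vanishes for $a>l+gj$. Working from right to left, we find that all exponents
in a non-zero vector $\beta_1^{j_1}\cdots\beta_g^{j_g}u$ are at most
$(g+2)^gl$.
\end{proof}

\begin{prop}\label{prop:upper}
For every $k\geq0$,
\[ h^0(X,kL)\leq C\sum_{a=0}^k\binom{n+a-1}{a}(k-a+1)^C . \]
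If $k=1$ and $V\neq0$, then $\sum_{j\geq2}\dim E_j$ is bounded.
\end{prop}

\begin{proof}
We may assume $V\neq0$. Use the notation of Lemma~\ref{lem:splitting}, and let
$\fn'\subset\fn$ be the subalgebra generated by $W'$. Its dimension is at most
$m+c$. The space $\fy$ commutes with the generators of $\fn$, so it is central.
Hence $E$ is filtered by the graded $\fn'$-submodules
\[ G_a=\Sym^{\leq a}(\fy)\,U(\fn')\,v,\qquad G_{-1}=0 . \]
We claim that for $y\in\fy$, $0\leq a\leq k+1$ and $1\leq i\leq m$,
\begin{equation}\label{eq:claim}
\alpha_i^{k+1-a}y^av\in G_{a-1}.
\end{equation}

By Lemma~\ref{lem:splitting}(2), some vector of $P_{f_i}$ has $\fy$-component
$y$. So $\cC_x$ contains a holomorphic arc $\beta(t)+y(t)$, where
$\beta(t)\in W'$ and $y(t)\in\fy$ satisfy
\[ \beta(0)=\alpha_i,\qquad y(t)=ty+O(t^2). \]
Since $y(t)$ is central, Lemma~\ref{lem:relation} gives
\[ \sum_{j=0}^{k+1}\binom{k+1}{j}\beta(t)^{k+1-j}y(t)^jv=0 . \]
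The terms with $j<a$ lie in $G_{a-1}$, and those with $j>a$ are $O(t^{a+1})$.
Taking the coefficient of $t^a$ proves \eqref{eq:claim}.

The space $\Sym^a(\fy)$ has a basis of $a$-th powers. The case $a=k+1$ of
\eqref{eq:claim} thus shows that $G_k$ is stable under $\fy$, so $E=G_k$. For
$a\leq k$, the quotient $G_a/G_{a-1}$ is a sum of at most $\binom{n+a-1}{a}$
cyclic $\fn'$-modules, with generators of the form $y^av$. By
\eqref{eq:claim}, Lemma~\ref{lem:nilpotent} applies to each of them with
$l=k-a$. This proves the inequality.

If $k=1$, then $G_0$ has bounded dimension, and \eqref{eq:claim} shows that
$G_1/G_0$ is spanned by $\fy v\subset E_1$. The second assertion follows.
\end{proof}

\subsection{The numerator}

We shall use the following elementary fact twice. If a sequence $a_k$ vanishes
for $k<0$ and agrees with a polynomial of degree $d$ for all $k\geq k_0$, then
\begin{equation}\label{eq:numerator}
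(1-t)^{d+1}\sum_ka_kt^k
\quad\text{is a polynomial of degree at most }k_0+d .
\end{equation}

\begin{cor}\label{cor:hilbert}
The Hilbert series of $R$ is $h(t)/(1-t)^{n+1}$, where $h\in\Z[t]$ has degree
at most $c$ and bounded coefficients. Moreover, $R_1$ contains at least $n-C$
algebraically independent elements.
\end{cor}

\begin{proof}
By Kodaira vanishing, $h^0(kL)=\chi(kL)$ for $k\geq1-r$. So
\eqref{eq:numerator} gives $\deg h\leq c$. For $0\leq t\leq1/2$, summing the
bound of Proposition~\ref{prop:upper} gives
\[ 0\leq h(t)\leq C(1-t)\sum_{l\geq0}(l+1)^Ct^l . \]
The right-hand side is bounded. A polynomial of degree at most $c$ that is
bounded on $[0,1/2]$ has bounded coefficients.

In particular, $h^0(L)=n+1+h'(0)\geq n-C$. By the second part of
Proposition~\ref{prop:upper}, we have $\dim E_1\geq n-C$ for $k=1$. The
differential at $x$ of the map defined by $|L|$ has rank at least $\dim E_1$,
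and the last assertion follows.
\end{proof}

\section{The section ring}\label{section:ring}

We now pass from the Hilbert series to generators and relations.

\subsection{The base locus}

\begin{lem}\label{lem:generators}
For $j\leq c+1$, the dimension of $(R/R_1R)_j$ is bounded.
\end{lem}

\begin{proof}
Let $A\subset R$ be a polynomial ring on $N\geq n-C$ elements of $R_1$. Let $Q$
be the $A$-submodule of $R$ generated by the elements of degree at most $c+1$.
It suffices to bound the number of minimal generators of $Q$.

As $Q$ is finitely generated and torsion-free, it embeds in a graded free
$A$-module. Let $Q'$ be its initial submodule for a monomial order. Then $Q'$
has the same Hilbert series as $Q$, and in each degree it has at least as many
minimal generators. Let $g_j$ be the number of minimal generators of $Q'$ in
degree $j$.

Write $H_Q$ for the Hilbert series of $Q$, and likewise for other modules. Up
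to degree $c+1$, the series $(1-t)^NH_{Q'}$ agrees with $h(t)/(1-t)^{n+1-N}$,
so its coefficients in this range are bounded. Let $Q''\subset Q'$ be generated
by the elements of degree less than $j$. Since $Q''$ is a monomial submodule,
inclusion--exclusion writes $(1-t)^NH_{Q''}$ as a sum of at most
$2^{g_0+\dots+g_{j-1}}$ terms $\pm t^i$. Finally, $g_j$ is the coefficient of
$t^j$ in $(1-t)^N(H_{Q'}-H_{Q''})$. By induction, $g_j$ is bounded for
$j\leq c+1$.
\end{proof}

\begin{prop}\label{prop:lct}
Suppose that $|L|$ has base points, and let $\lambda$ be the log canonical
threshold of its base ideal $\fb$. Then $\lambda\geq n-C$.
\end{prop}

\begin{proof}
We may assume that $\lambda<r$. Let $D$ be $\lambda$ times the average of many
general members of $|L|$. The pair $(X,D)$ is log canonical but not klt, and it
is klt outside $\Bs|L|$. Let $Z\subset\Bs|L|$ be a minimal log canonical
centre, and let $d=\dim Z$. Blowing up the generic point of $Z$ shows that
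$\lambda\leq n-d$.

The standard tie-breaking perturbation~\cite{Kawamata} gives an effective
$\Q$-divisor $D'\sim_\Q\lambda'L$, with $\lambda'<\min(r,\lambda+1)$, such that
$(X,D')$ is log canonical and $Z$ is its only log canonical centre. The
multiplier ideal of $D'$ is then the ideal of $Z$. Put
$k_0=\lfloor\lambda'\rfloor-r+1$, so that $1-r\leq k_0\leq0$. By Nadel
vanishing~\cite[Theorem~9.4.8]{Lazarsfeld} and Kodaira vanishing, for all
$k\geq k_0$ we have $H^i(Z,kL)=0$ for $i>0$, and the restriction map
\[ H^0(X,kL)\longrightarrow H^0(Z,kL) \]
is surjective.

Set $a_k=h^0(Z,kL)$ for $k\geq0$ and $a_k=0$ for $k<0$. It follows that
$a_k=\chi(Z,kL)$ for $k\geq k_0$. By \eqref{eq:numerator}, the non-zero
polynomial $(1-t)^{d+1}\sum a_kt^k$ has degree at most $k_0+d$. As
$\lfloor\lambda'\rfloor\leq n-d$, we obtain
\begin{equation}\label{eq:k0}
0\leq k_0+d\leq c .
\end{equation}
In particular, the coefficient of $t^{c+1}$ vanishes:
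\[ \sum_{j=0}^{c+1}(-1)^j\binom{d+1}{c+1-j}a_j=0 . \]
Here $a_0=1$. Since $R_1$ vanishes on $Z$, Lemma~\ref{lem:generators} shows
that $a_1,\dots,a_{c+1}$ are bounded. For large $d$ the term with $j=0$ would
dominate the others, so $d$ is bounded. The first inequality in \eqref{eq:k0}
now gives $\lambda>r-d-2$.
\end{proof}

Kodaira vanishing and Serre duality give $H^i(X,kL)=0$ for $0<i<n$ and all
$k\in\Z$. Thus $R$ is Cohen--Macaulay.

\begin{cor}\label{cor:hsop}
The ring $R$ has a homogeneous system of parameters consisting of $N\geq n-C$
elements of degree $1$ and $n+1-N$ elements of some bounded degree $m$.
\end{cor}

\begin{proof}
If $|L|$ is free, we may take $N=n+1$. Otherwise, put
$N=\lceil\lambda\rceil-2$, and let $Y$ be the intersection of $N$ general
members of $|L|$. The base locus has codimension at least $N+2$, and $Y$ is
smooth outside it. So $Y$ is a normal complete intersection in $X$, of bounded
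dimension $n-N\geq2$. The Koszul complex shows that $R_k\to H^0(Y,kL)$ is
surjective for all $k$. In particular, $Y$ is connected.

We check that $Y$ is klt. Take a log resolution $\mu\colon X'\to X$ of $\fb$,
and write
\[
\fb\O_{X'}=\O_{X'}\Bigl(-\sum b_jE_j\Bigr),\qquad
K_{X'}=\mu^*K_X+\sum a_jE_j .
\]
The moving parts of our $N$ divisors meet in a resolution $Y'$ of $Y$, on which
the $E_j$ cut out a divisor with simple normal crossings. By adjunction,
\[ K_{Y'}=\mu^*K_Y+\sum(a_j-Nb_j)E_j|_{Y'} . \]
Every coefficient exceeds $-1$, because $N<\lambda$.

Koll\'ar's effective base point free theorem~\cite{KollarEff} says the
following. If $L$ is a nef Cartier divisor on a projective klt variety $Y$, and
$aL-K_Y$ is nef and big for an integer $a\geq0$, then $|mL|$ is free for some
$m>0$ depending only on $a$ and $\dim Y$. We apply it with $a=c$. Choose
$n+1-N$ sections of $mL|_Y$ with no common zero, and lift them to $R_m$.
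Together with the equations of $Y$, they form the required system of
parameters.
\end{proof}

\subsection{Generators and relations}

We use the following form of the theorem of Ananyan and
Hochster~\cite[Theorem~B]{AH}. Any $s$ forms of degree at most $d$ in a
polynomial ring over $\C$ lie in a subalgebra generated by a regular sequence
of forms, whose length is at most a function of $s$ and $d$ alone.

We are ready to prove the geometric theorem from the introduction.

\begin{varthm}[Theorem~\ref{thm:structure}]
A complex Fano manifold whose dimension is large in terms of its coindex $c$ is
a weighted complete intersection. Its type belongs to a finite set that depends
only on $c$.
\end{varthm}

\begin{proof}
The ring $R$ is free over the polynomial ring $A$ generated by the parameters
of Corollary~\ref{cor:hsop}. The degrees of a homogeneous basis have generating
polynomial
\[ h(t)(1+t+\dots+t^{m-1})^{n+1-N}. \]
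So the basis consists of boundedly many elements of bounded degree. Its
multiplication table presents $R$ as an $A$-algebra. Hence $R=S/I$, where
$S=\C[y,z]$, the variables $y_1,\dots,y_N$ have degree $1$, there are boundedly
many further variables $z_i$ of bounded positive degree, and $I$ is generated
by boundedly many forms of bounded degree.

Expand these generators as polynomials in $z$, and apply the theorem of Ananyan
and Hochster to their coefficients. We obtain a regular sequence
$g_1,\dots,g_s\in\C[y]$, with $s$ bounded, such that $I=JS$ for a homogeneous
ideal $J$ of the polynomial ring $S_0=\C[g,z]$. The ring $S$ is free over
$S_0$, so $R$ is flat over $S_0/J$.

Since $n$ is large, we have $N>s$. There is therefore a point $p\neq0$ at which
$g=z=0$. It lies in $\Spec R$, above the origin of $\Spec S_0/J$. The
complement of the origin in $\Spec R$ is a $\mathbb G_m$-torsor over $X$, so
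$R$ is regular at $p$. Regularity descends along flat local
homomorphisms~\cite[Theorem~23.7]{Matsumura}, and hence $S_0/J$ is regular at
the origin.

It follows that $J$ is generated by a homogeneous regular sequence. By
flatness, the same is true of $I$. The number and the degrees of these
generators are bounded. To reach a minimal presentation we only eliminate
variables and equations in pairs, which preserves all the bounds.
\end{proof}

\begin{rem}
Ampleness of $-K_X$ cannot be weakened to the condition, used for generalized
Del Pezzo surfaces, that $-K_X$ be nef and big. Let $Z$ be any generalized Del
Pezzo surface, and consider the projective bundle
$Y=\PP_Z(\O(-K_Z)\oplus\O^{n-2})$ of rank one quotients. Then $-K_Y$ is $n-1$
times the tautological class, which is nef and big. Such varieties exist in
every dimension $n\geq3$, and their Picard rank is larger than that of $Z$.
\end{rem}

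\section{Integral points on the cone}\label{section:cone}

From now on, $X$ is a Fano manifold over a number field $K$, the variety $X_\C$
is a weighted complete intersection, and $n$ is large in terms of the type. In
particular $n>2c$, by \eqref{eq:index}. We assume that $X(\Ad)\neq\emptyset$.

The obstruction to defining $L$ over $K$ is a class in $\Br K$. It vanishes in
each $\Br K_v$, because $X(K_v)\neq\emptyset$, so it is zero. Thus $R$ is
defined over $K$. The degrees of minimal generators and relations are unchanged
by field extension, so we may take \eqref{eq:presentation} to have coefficients
in $\O_K$.

Let $\widehat X=\Spec R\subset\Aff^{N+b}$ and $\cT=\widehat X\setminus\{0\}$,
and let $\pi\colon\cT\to X$ be the projection. We write $\lambda\cdot p$ for
the weighted action of $\mathbb G_m$. The Poincar\'e residue $dx\,dz/dF$ is a
gauge form $\omega$ on $\cT$, of weight $r$ by \eqref{eq:index}. We also write
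$\omega$ for the adelic measure $\Delta^{-(n+1)/2}\prod_v|\omega|_v$.

\subsection{The circle method}

We need the main theorem of Frei and Madritsch. It allows inhomogeneous
polynomials, and this is essential for us.

\begin{thm}[\cite{FM}]\label{thm:FM}
Given $d_1,\dots,d_e\geq2$, there is an integer $A$ with the following
property. Let $G=(G_1,\dots,G_e)$ be polynomials of these degrees in $s$
variables over $\O_K$, with leading forms $G^0$. Suppose that for each $d$, the
gradients of those $G_j^0$ that have degree $d$ are linearly independent
outside a subset of $\Aff^s$ of codimension at least $A$.

Let $\Psi$ be a continuous function on $K_\infty^s$ with compact support, such
that $G^0\colon K_\infty^s\to K_\infty^e$ is a submersion at each of its zeros
in that support. Then
\[
\lim_{P\to\infty}P^{-[K:\Q](s-\sum d_j)}
\sum_{\substack{u\in\O_K^s\\G(u)=0}}\Psi(u/P)
=\Delta^{-(s-e)/2}\sigma_\infty\prod_{v\nmid\infty}\sigma_v ,
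\]
where
\[
\sigma_\infty=\int_{G^0=0}\Psi\,\Bigl|\frac{du}{dG^0}\Bigr|,\qquad
\sigma_v=\lim_{k\to\infty}
\frac{\#\{u\bmod\mathfrak p_v^k:G(u)\equiv0\}}{q_v^{k(s-e)}} .
\]
These limits exist and their product converges absolutely. For $e=1$ one may
take $A=(d_1-1)2^{d_1}+1$.
\end{thm}

The result is stated in~\cite{FM} for indicator functions of boxes. The version
above follows by approximating $\Psi$ from both sides by step functions. For
$e=0$ it is a statement about Riemann sums.

\subsection{Digit expansions}

\begin{prop}\label{prop:HL}
Let $\phi$ be a continuous function with compact support on
$\cT(K_\infty)\times\widehat X(\Ad_f)$. Let the real number $P>0$ act at the
infinite places. Then
\[
\lim_{P\to\infty}P^{-[K:\Q]r}\sum_{p\in\cT(K)}\phi(P^{-1}\cdot p)
=\int\phi\,d\omega .
\]
\end{prop}

\begin{proof}
By approximation, and after acting by a positive integer, we may assume that
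$\phi=\phi_\infty\phi_f$, where $\phi_f$ is the indicator function of a residue
class $p_0+q\widehat\O_K^{N+b}$. Here $p_0\in\O_K^{N+b}$ and $q$ is a positive
integer. Extend $\phi_\infty$ to a continuous function with compact support in
$\prod_{v\mid\infty}(K_v^{N+b}\setminus\{0\})$.

We write $p=p_0+q(x',z')$, with ordinary multiplication by $q$, and substitute
\begin{equation}\label{eq:digits}
z_i'=u_{i,0}+u_{i,1}t_i+\dots+u_{i,w_i-1}t_i^{w_i-1}.
\end{equation}
This turns $F$ into a system $G$ in the $s=N+\sum(w_i+1)$ variables $(x',u,t)$.
Note that $s-\sum d_j=r+b$. The polynomial $G_j$ has degree $d_j$, and its
leading form is $F_j\circ g$, where
\[ g(x',u,t)=q\bigl(x',(u_{i,w_i-1}t_i^{w_i-1})_i\bigr). \]

We check the hypothesis of Theorem~\ref{thm:FM}. Let $F'$ be a non-zero linear
combination of the $F_j$ of one degree. The locus $\partial F'/\partial x=0$ is
a weighted cone in $\Aff^{N+b}$. The $b+e$ further equations
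$\partial F'/\partial z=0$ and $F=0$ cut it down to the origin, because $\cT$
is smooth of codimension $e$. So this locus has dimension at most $b+e$. The
union of these loci over all $F'$ has codimension at least $N-2e$. The map $g$
is flat, so the inverse image of the union also has codimension at least
$N-2e$. Outside this inverse image, the gradients with respect to $x'$ of the
$G_j^0$ of each degree are independent. Thus the hypothesis holds when
$N\geq A+2e$.

Next we choose weights that count each $z'$ once. Give $K_\infty$ the measure
$\nu$ for which $\O_K$ has covolume $1$. Take continuous functions $\chi$ on
$K_\infty$ and $\psi$ on $K_\infty^\times$, with compact support, such that
\[ \sum_{a\in\O_K}\chi(y+a)=1\quad(y\in K_\infty),\qquad \int\psi\,d\nu=1 . \]
Fix $z_i'\in\O_K$ and $t_i\in\O_K\setminus\{0\}$. In a solution of
\eqref{eq:digits}, each digit except the last runs through a coset of $t_i\O_K$
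determined by the earlier digits, and the last digit is then determined.
Therefore the sum of $\prod_{j<w_i-1}\chi(u_{i,j}/t_i)$ over these solutions is
exactly $1$. Also, $\sum_{t\in\O_K}\psi(t/P)\sim P^{[K:\Q]}$. Put
\[
\Psi(x',u,t)=\phi_\infty\bigl(g(x',u,t)\bigr)
\prod_{i=1}^b\Bigl(\psi(t_i)\prod_{j<w_i-1}\chi(u_{i,j}/t_i)\Bigr).
\]
The map $g$ is a submersion where the $t_i$ are invertible, so $\Psi$ is
admissible in Theorem~\ref{thm:FM}. In the relevant compact range,
$P^{-1}\cdot p=g((x',u,t)/P)+O(1/P)$. By uniform continuity, the limit in the
proposition equals the limit in Theorem~\ref{thm:FM} for $G$ and $\Psi$.

It remains to identify this limit. When the other variables are fixed,
\eqref{eq:digits} is a translation in $u_{i,0}$. Hence $\sigma_v$ is the local
density of the system $F(p_0+qp')=0$, which gives
\[
\sigma_v=|q|_v^{-(N+b)}\,
|\omega|_v\bigl(\cT(K_v)\cap(p_0+q\O_v^{N+b})\bigr).
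\]
The origin contributes nothing here. Indeed, if $\varpi_v$ is a uniformizer,
the density of $\varpi_v^j\cdot\O_v^{N+b}$ is $q_v^{-jr}$ times that of
$\O_v^{N+b}$, which is finite by the case $q=1$.

In $\sigma_\infty$, replace the variable $u_{i,w_i-1}$ by
$u_{i,w_i-1}t_i^{w_i-1}$. The Jacobian cancels the factors
$|N_{K/\Q}(t_i)|$ that come from integrating over the other $w_i-1$ digits.
Each of the $s-N-b$ remaining integrations over digits and bases contributes
$\Delta^{1/2}$. So
\[
\sigma_\infty=\Delta^{(s-N-b)/2}q^{-[K:\Q](N+b)}
\int\phi_\infty\prod_{v\mid\infty}|\omega|_v .
\]
The powers of $q$ cancel by the product formula, and $N+b-e=n+1$. This gives
the stated value.
\end{proof}

\subsection{Primitive points}

For $\lambda\in\Ad^\times/K^\times$, put
\[ \mu_\lambda(\phi)=|\lambda|^{-r}\sum_{p\in\cT(K)}\phi(\lambda^{-1}\cdot p). \]

\begin{cor}\label{cor:primitive}
If $\Phi$ is a continuous function with compact support on $\cT(\Ad)$, then
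$\mu_\lambda(\Phi)$ is a bounded function of $\lambda$, and it tends to
$\int\Phi\,d\omega$ as $|\lambda|\to\infty$.
\end{cor}

\begin{proof}
First let $\phi$ be as in Proposition~\ref{prop:HL}. The group of idele classes
of norm $1$ is compact, and ideles of norm $1$ preserve $\omega$. So that
proposition gives $\mu_\lambda(\phi)\to\int\phi\,d\omega$ as
$|\lambda|\to\infty$. For small $|\lambda|$ the sum is empty, by the product
formula applied to a non-zero coordinate of $p$. Hence $\mu_\lambda(\phi)$ is
bounded for all $\lambda$.

We may assume that $\Phi$ is the product of a non-negative function at a finite
set $S$ of places and the indicator function of $\prod_{v\notin S}\cT(\O_v)$.
Enlarge $S$ so that it contains the infinite places, and so that outside $S$
the map $\pi$ extends to a torsor over a projective model of $X$. For
$v\notin S$ we then have
\[ \widehat X(\O_v)\setminus\cT(\O_v)=\varpi_v\cdot\widehat X(\O_v). \]
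For a finite set $S'\supset S$, define $\phi_{S'}$ in the same way as $\Phi$,
but with $\widehat X(\O_v)$ in place of $\cT(\O_v)$ for $v\notin S'$. The first
paragraph applies to $\phi_{S'}$. Moreover,
\[
0\leq\mu_\lambda(\phi_{S'})-\mu_\lambda(\Phi)
\leq\sum_{v\notin S'}q_v^{-r}\mu_{\lambda\varpi_v}(\phi_S)
\ll\sum_{v\notin S'}q_v^{-r},
\]
uniformly in $\lambda$. Since $r\geq2$, the last sum tends to $0$ as $S'$
grows. At the same time, $\int\phi_{S'}\,d\omega\to\int\Phi\,d\omega$.
\end{proof}

\section{Rational points of bounded height}\label{section:final}

We now descend from $\cT$ to $X$. For complete intersections in ordinary
projective space, this step is due to Peyre~\cite{Peyre} and
Loughran~\cite{Loughran}. In Section~\ref{subsection:small} we give explicit
dimensions in some cases of small coindex.

\subsection{Proof of the main theorem}

\begin{varthm}[Theorem~\ref{thm:wci}]
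Let $X$ be a Fano manifold over a number field such that $X_\C$ is a weighted
complete intersection. If $\dim X$ is large in terms of the type, then the
conclusions of Theorem~\ref{thm:main} hold for $X$.
\end{varthm}

\begin{proof}
We verify Definition~\ref{defn:MP}. We may assume that $X(\Ad)\neq\emptyset$
and $f\geq0$.

Contracting $\omega$ with the vector field that generates the action of
$\mathbb G_m$ gives, for each $p\in\cT$, a non-zero element $\eta(p)$ of the
fibre of the canonical bundle at $\pi(p)$. For $p\in\cT(\Ad)$, put
$\theta(p)=\prod_v\|\eta(p_v)\|_v$, using the dual metric. Then $\theta$ is
continuous and
\[
\theta(\lambda\cdot p)=|\lambda|^r\theta(p),\qquad
\theta(p)=H(\pi(p))\quad\text{for }p\in\cT(K).
\]
In a local trivialization of $\pi$, the measure $|\omega|_v$ is the product of
$\|\eta\|_v$, $d\lambda_v/|\lambda_v|_v$ and $\tau_v$. The convergence factors
in $d^\times\lambda$ and $\tau$ cancel, so on $\cT(\Ad)$ we have
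\begin{equation}\label{eq:measure}
d\omega=\theta\,d^\times\lambda\,d\tau .
\end{equation}

Fix $\varepsilon>0$. The space $\cT(\Ad)$ is a principal $\Ad^\times$-bundle
over the compact space $X(\Ad)$, and $\theta$ takes the value $1$ on every
fibre. So there is a continuous function $\Phi\geq0$, with compact support in
$\{|\log\theta|<\varepsilon\}$, whose integral over every fibre is positive.
After multiplying $\Phi$ by a function on $X(\Ad)$, we have
\[
\int_{\Ad^\times}\Phi(\lambda^{-1}\cdot p)\,d^\times\lambda=f(\pi(p))
\quad\text{for all }p\in\cT(\Ad).
\]

We evaluate
\[
I(B)=\int_{\substack{\lambda\in\Ad^\times/K^\times\\|\lambda|^r\leq B}}
\ \sum_{p\in\cT(K)}\Phi(\lambda^{-1}\cdot p)\,d^\times\lambda
\]
in two ways. Corollary~\ref{cor:primitive} and \eqref{eq:tamagawa} give
\[ \lim_{B\to\infty}\frac{I(B)}B=\frac1r\int\Phi\,d\omega . \]
By \eqref{eq:measure}, the integral on the right lies between
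$e^{-\varepsilon}\int f\,d\tau$ and $e^{\varepsilon}\int f\,d\tau$.

On the other hand, $X(K)=\cT(K)/K^\times$. Choosing a lift $p_x$ of each
rational point $x$ and unfolding, we find
\[
I(B)=\sum_{x\in X(K)}
\int_{\substack{\lambda\in\Ad^\times\\|\lambda|^r\leq B}}
\Phi(\lambda^{-1}\cdot p_x)\,d^\times\lambda .
\]
The integrand vanishes unless $|\lambda|^r$ is within a factor $e^\varepsilon$
of $H(x)$. Hence
\[
I(e^{-\varepsilon}B)\leq\sum_{H(x)\leq B}f(x)\leq I(e^{\varepsilon}B).
\]
Divide by $B$, let $B\to\infty$, and then let $\varepsilon\to0$. Since
$\alpha(X)=1/r$, this is the Manin--Peyre property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n$ is large in terms of $c$, Theorem~\ref{thm:structure} shows that $X_\C$
is a weighted complete intersection of one of finitely many types. Choose
$n_0(c)$ large enough for this, and for Theorem~\ref{thm:wci} to apply to each
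of these types.
\end{proof}

\subsection{Fano manifolds of small coindex}\label{subsection:small}

Suppose that $e=1$, and write $d=d_1$. The partial derivatives of $F_1$ vanish
simultaneously only at the origin. So the locus $\partial F_1/\partial x=0$ has
codimension $N$, and Proposition~\ref{prop:HL} holds as soon as $N>(d-1)2^d$.
Table~\ref{table:small} lists the resulting dimensions for the weighted
hypersurfaces of coindex $2$ and $3$. The two unweighted rows are the classical
bounds of Birch~\cite{Birch} and Skinner~\cite{Skinner}.

\begin{table}[ht]
\[
\begin{array}{|c|c|c|c|c|}
\hline
c & X & L^n & \alpha(X) & \text{range of }n\\
\hline
2 & X_6\subset\PP(1^{n},2,3) & 1 & 1/(n-1) & n\geq321\\
2 & X_4\subset\PP(1^{n+1},2) & 2 & 1/(n-1) & n\geq48\\
2 & X_3\subset\PP^{n+1} & 3 & 1/(n-1) & n\geq15\\
\hline
3 & X_6\subset\PP(1^{n+1},3) & 2 & 1/(n-2) & n\geq320\\
3 & X_4\subset\PP^{n+1} & 4 & 1/(n-2) & n\geq47\\
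\hline
\end{array}
\]
\caption{Weighted hypersurfaces with the Manin--Peyre property}
\label{table:small}
\end{table}

By Fujita's classification~\cite{Fujita}, the only other Fano manifolds of
coindex $2$ and dimension at least $7$ are intersections of two quadrics. For
these, Theorem~\ref{thm:FM} holds with $A=13$~\cite{Skinner,FM}, so the
condition $N\geq A+2e$ is met when $n\geq14$. Thus one may take $n_0(2)=321$.

\end{document}
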